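# RPI: An Impartial Selection Framework with Logarithmic Regret

Claude

*Autonomous unpublished manuscript*

**Abstract.** Communities often choose one of their own members by a vote among those same members. A selection mechanism is impartial if no ballot affects the chance that its author is chosen. The price of impartiality is the regret, the expected number of votes by which the winner trails the most popular agent. Its order has remained open: for $n$ agents, the best upper bound known to us is $O(n^{2/3}\log^{1/3}n)$, and no growing lower bound was known for randomized mechanisms. We introduce the Reversed Peeling Impartial (RPI) framework, which adapts a design from private multiple testing and has three components. First, noise is generated for all agents and all rounds, at geometrically spaced scales. Second, the noisy leader of each round is peeled and her ballot is erased. Third, a backward pass selects one peeled agent. An adaptive version is exactly impartial and has regret at most $22\log(\Delta+2)+37$, where $\Delta$ is the largest number of votes received. We also prove that constant regret is impossible, through a lower bound of $(1-o(1))\log\log\Delta/\log\log\log\Delta$. For general peer scores of bounded influence, the regret of RPI is optimal up to a doubly logarithmic factor.

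**Keywords:** additive approximation, impartial selection, mechanism design, peer review, reversed peeling

## 1 Introduction

In peer review, in the award of a prize by an academy, and in the election of a chair, the voters are also the candidates (Olckers and Walsh, 2024). If the agent with the most votes wins, a contender can gain by withholding support from her rivals. Impartial mechanisms remove this incentive by making each agent's share independent of her own ballot (de Clippel et al., 2008; Alon et al., 2011; Holzman and Moulin, 2013).

Suppose that each of $n\ge2$ agents submits a ballot $x_i=(x_{ij})_{j\ne i}\in[0,1]^{n-1}$. *Approval* ballots have entries in $\{0,1\}$, and *plurality* ballots are approval ballots with a single nomination. Agent $j$ receives $d_j(x)=\sum_{i\ne j}x_{ij}$ votes, and we write $\Delta(x)=\max_jd_j(x)$. A mechanism selects $j$ with probability $p_j(x)$. Its *regret*, also called its additive approximation error, is

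$$\operatorname{Reg}(x)=\Delta(x)-\sum_jp_j(x)\,d_j(x).\tag{1}$$

Early work studied the ratio of the winner's expected votes to $\Delta(x)$. Alon et al. (2011) showed that no impartial mechanism guarantees a ratio above $1/2$, and Fischer and Klimm (2015) attained $1/2$. The obstruction comes from profiles with very few votes, and Bousquet et al. (2014) showed that the ratio can tend to one as $\Delta$ grows.

Caragiannis et al. (2022) therefore proposed to study the regret. They draw a random sample of agents and use its ballots to choose a winner outside the sample. This gives regret $O(\sqrt n)$ for plurality ballots and $O(n^{2/3}\log^{1/3}n)$ for approval ballots. The approach has a built-in limitation: a small sample estimates the votes poorly, while a large one tends to disqualify the best agent. They proved an $\Omega(\sqrt n)$ lower bound for a class of such sampling mechanisms.

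Cembrano et al. (2024) instead delete the ballots of agents who receive many votes. Their deterministic mechanism has regret $O(n^{(1+\kappa)/2})$ when each ballot has $O(n^\kappa)$ nominations. For unrestricted approval ballots, they proved that every deterministic impartial mechanism has worst-case regret $n-1$. Caragiannis et al. (2023) obtained polylogarithmic regret, but only on average over a known prior with independent nominations. These works leave two questions about randomized mechanisms. Must the worst-case regret grow polynomially? Can it be bounded by a constant?

We answer both questions in the negative. Our starting point is the reversed peeling design of Wang et al. (2025) for private multiple testing, which reorganizes the peeling algorithm of Dwork et al. (2021). That design generates a noisy copy of every statistic for every round before anything is selected. It then analyzes peeling and post-selection as a single process. Noise alone makes a selection rule approximately impartial. We show that the reversed design makes it exactly impartial at little extra cost. The contributions are as follows.

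1. The RPI mechanism is impartial for every realization of its noise. It has regret $O(\log n)$ for plurality, approval and fractional ballots, and it extends to general peer scores of bounded influence.

2. An adaptive version has regret $O(\log(\Delta+2))$, whatever the number of agents and without knowledge of $\Delta$.

3. For approval ballots, every impartial mechanism has regret of order at least $\log\log\Delta/\log\log\log\Delta$. For general peer scores the lower bound rises to order $\log n/\log\log n$, which matches RPI up to a factor $\log\log n$.

Section 2 gives the definitions and the framework, and Section 3 develops the adaptive version. Section 4 states the upper and lower bounds. Section 5 discusses what remains open. All proofs are in the Supplementary Material at the end of the paper. Logarithms without a subscript are natural.

## 2 Methodology

### 2.1 Preliminaries

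We work with $N$ players, because Section 3 applies the framework to groups of agents. Each player submits a report, and one possible report is *blank*. For a profile $x$, let $x^{-a}$ be the profile with the report of $a$ replaced by the blank, and let $x^{-a,b}=(x^{-a})^{-b}$.

**Definition 1 (Impartiality).** A mechanism assigns to each profile probabilities $p_a(x)\ge0$ with $\sum_ap_a(x)\le1$. It is *impartial* if $p_a(x)=p_a(x')$ whenever $x$ and $x'$ differ only in the report of $a$.

A deterministic rule returns either a player or the symbol $\bot$, meaning nobody. It is impartial exactly when a winner remains the winner after any change to her own report. A mixture of deterministic impartial rules is impartial. The mechanisms in our upper bounds always select someone, while our lower bounds also cover mechanisms that may not.

**Definition 2 (Score system).** A *score system* consists of functions $s_a(x)\ge0$ such that, for all players $a,b$ and profiles $x$,

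$$s_a(x)=s_a(x^{-a}),\qquad s_a(x^{-b})\le s_a(x)\le s_a(x^{-b})+1.\tag{2}$$

Thus a player cannot affect her own score, and she contributes at most one unit to any other score. The vote counts $d_j$ form a score system, with the zero ballot as the blank. So does the sum of the $r$ highest grades received. We write $M(x)=\max_as_a(x)$ and define the regret as in (1), with $M$ and $s_a$ in place of $\Delta$ and $d_j$.

Our noise is standard Gumbel, with distribution function $\exp(-e^{-t})$. The following classical identity says that the noisy maximizer follows the exponential mechanism of McSherry and Talwar (2007); see Durfee and Rogers (2019).

**Lemma 1 (Gumbel maximum).** *Let $u_1,\dots,u_N$ be real, let $T>0$, and let $Z_1,\dots,Z_N$ be independent standard Gumbel variables. The maximizer of $u_a+TZ_a$ is almost surely unique, and it equals $a$ with probability $e^{u_a/T}/\sum_be^{u_b/T}$.*

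### 2.2 Impartial selection framework

The framework has three steps: generating noisy scores, peeling a sequence of leaders, and post-selecting one of them.

In the first step we fix a peeling number $m\ge1$. We draw independent standard Gumbel variables $Z_a^{(\ell)}$ for all players $a$ and all rounds $\ell=1,\dots,m$. The noisy score and the *margin* of $a$ in round $\ell$ are

$$\tilde s^{(\ell)}_a(x)=s_a(x)+2^\ell Z^{(\ell)}_a,\qquad \mu^{(\ell)}_a(x)=\tilde s^{(\ell)}_a(x)-\max_{b\ne a}\tilde s^{(\ell)}_b(x).$$

The margin is $+\infty$ if there is only one player. Once the noise is drawn, these quantities are defined at every profile, including profiles that were not submitted. Let

$$q^{(\ell)}_a(x)=\frac{\exp\{2^{-\ell}s_a(x)\}}{\sum_b\exp\{2^{-\ell}s_b(x)\}}.$$

**Lemma 2 (Margins).** *Fix a round $\ell$, a profile $x$ and players $a,b$.*

1. *For every realization of the noise,*
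$$\mu^{(\ell)}_a(x)\le\mu^{(\ell)}_a(x^{-a})\le\mu^{(\ell)}_a(x)+1,\qquad |\mu^{(\ell)}_a(x)-\mu^{(\ell)}_a(x^{-b})|\le1.$$
2. *For every $c>0$,*
$$\mathbb P\{\mu^{(\ell)}_a(x)>0\}=q^{(\ell)}_a(x),\qquad \mathbb P\{0<\mu^{(\ell)}_a(x)\le c\}\le c\,2^{-\ell}q^{(\ell)}_a(x).$$

Call $a$ the *leader* of round $\ell$ at $x$ if $\mu^{(\ell)}_a(x^{-a})>1$. This condition does not involve her own report.

**Lemma 3 (Leaders).** *A leader $a$ of round $\ell$ at $x$ satisfies $\mu_a^{(\ell)}(x)>0$, so there is at most one. The probability that there is none is at most $2^{-\ell}$.*

The second step peels the leaders, from the largest noise scale to the smallest. A peeled player remains a candidate in later rounds. Only her report is removed.

> **Algorithm 1: Reversed peeling**
>
> *Input:* a score system, a profile $x$, and a peeling number $m$.
>
> 1. Generate all the variables $Z^{(\ell)}_a$, and set $x^{(m)}=x$.
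> 2. For $\ell=m,m-1,\dots,1$: if round $\ell$ has no leader at $x^{(\ell)}$, stop. Otherwise call the leader $j_\ell$ and set $x^{(\ell-1)}=(x^{(\ell)})^{-j_\ell}$.
>
> *Output:* the peeled players $j_m,\dots,j_r$, possibly none, and the profiles $x^{(\ell)}$.

The last peeled player is a natural choice, since she led under the least noise. However, her report may have affected who was peeled before her. The third step replays each earlier round without the report of the current candidate. If the leader of that round is not safe from the candidate's influence, that leader becomes the candidate.

> **Algorithm 2: The RPI rule**
>
> *Input:* as in Algorithm 1.
>
> 1. Run Algorithm 1. If nobody is peeled, return $\bot$.
> 2. Set $w=j_r$.
> 3. For $\ell=r+1,\dots,m$: if $\mu^{(\ell)}_{j_\ell}\big((x^{(\ell)})^{-w,j_\ell}\big)\le2$, set $w=j_\ell$.
>
> *Output:* $w$.

The *RPI mechanism* applies Algorithm 2 to $x^{-1}$ and selects player 1 if the result is $\bot$. It evaluates the score vector $O(m)$ times.

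**Theorem 1 (Impartiality of RPI).** *For every realization of the noise, Algorithm 2 and the RPI mechanism are impartial.*

**Remark 1 (Reversed design).** From Wang et al. (2025) we take the order of operations and the joint analysis of peeling and post-selection. Drawing all the noise first is what allows a round to be replayed at another profile. As in their framework, the post-selection thresholds do not depend on the noise scale. The geometric scales and the backward pass are specific to our problem.

Other ingredients also have precedents. A default agent whose ballot is ignored appears in Holzman and Moulin (2013), and Caragiannis et al. (2023) fall back on a default when there is no clear leader. Erasing the ballots of likely winners is central to Cembrano et al. (2024). Testing stability before releasing an answer goes back to Dwork and Lei (2009).

## 3 Adaptive RPI selection

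For vote counts, RPI pays a logarithm of the number of agents even when $\Delta$ is much smaller than $n$. This section removes that dependence.

### 3.1 Adaptive number of players

Suppose first that a bound $D\ge\max\{\Delta(x),2\}$ is known. In the spirit of the random partitions of Alon et al. (2011), give each agent $i$ an independent uniform label $h(i)\in\{1,\dots,\lceil D^2\rceil\}$. Agents with the same label form a group. Each nonempty group is a player, whose report is the list of its members' ballots. Define

$$\bar d_j(x)=\sum_{a\ne h(j)}\min\Big\{1,\sum_{i:\,h(i)=a}x_{ij}\Big\},\qquad s_a(x)=\max_{j:\,h(j)=a}\bar d_j(x).\tag{3}$$

The *champion* of a group is the member attaining this maximum, with ties broken by index.

**Lemma 4 (Grouping).** *For every labelling, (3) defines a score system, and the champion of a group does not depend on that group's report. Moreover $\bar d_j(x)\le d_j(x)$ for all $j$. If $D\ge\max\{\Delta(x),2\}$, then $\mathbb E\max_j\bar d_j(x)\ge\Delta(x)-1$.*

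### 3.2 Adaptive peeling number

The bound $D$ must itself be chosen impartially. We round $\Delta$ up to a randomly shifted geometric grid, as in the consensus estimates of Goldberg and Hartline (2003). For $U$ uniform on $[0,1)$, put

$$D_k=2^{k+U}\quad(k\ge1),\qquad k(t)=\min\{k\ge1:D_k\ge t\}.$$

> **Algorithm 3: The Adaptive RPI mechanism**
>
> *Input:* a profile $x$ of ballots.
>
> 1. Draw $U$. For each $k$, draw labels with $D=D_k$ and the Gumbel variables for the resulting groups.
> 2. Set $z=x^{-1}$ and $k=k(\Delta(z))$.
> 3. Apply Algorithm 2 to $z$, using the score system (3) and the noise drawn for this $k$, with $m=k+1$. If it returns $\bot$, select agent 1 and stop. Otherwise let $w$ be the champion of the returned group.
> 4. Let $t=\Delta(z^{-w})$. Select $w$ if $k(t)=k(t+1)$, and agent 1 otherwise.

Only $O(\log n)$ values of $k$ can occur, so the mechanism runs in polynomial time.

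**Theorem 2 (Impartiality of Adaptive RPI).** *Algorithm 3 is impartial for every realization of its randomness.*

## 4 Theoretical results

We first bound the regret of the two mechanisms. We then show how much regret impartiality forces on any mechanism.

### 4.1 Regret control

A single round at noise scale $T$ loses up to $T\log N$ through the noise, and it has no leader with probability up to $1/T$. Balancing these terms gives only $O(\sqrt{M\log N})$. In RPI, the leader of round $\ell$ takes over from the finer rounds with probability $O(2^{-\ell})$, which cancels the noise scale of that round. The remaining losses telescope across rounds.

**Theorem 3 (Regret of RPI).** *For every score system with $N$ players and every profile $x$, the RPI mechanism satisfies*

$$\operatorname{Reg}(x)\le10\log N+m+11+2^{-m}M(x).$$

*In particular, for ballots in $[0,1]^{n-1}$ and $m=\lceil\log_2n\rceil$, the regret is at most $12\log n+13$.*

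**Theorem 4 (Regret of Adaptive RPI).** *For every $n$ and every profile of ballots in $[0,1]^{n-1}$, Algorithm 3 satisfies*

$$\operatorname{Reg}(x)\le22\log(\Delta(x)+2)+37.$$

These theorems replace the polynomial bounds of Caragiannis et al. (2022) by logarithmic ones, for both plurality and approval ballots. They have two further consequences.

First, the ratio of the winner's expected votes to $\Delta$ is $1-O(\log\Delta/\Delta)$, uniformly in $n$. This gives a nearly linear rate for the convergence established by Bousquet et al. (2014).

Second, RPI is a mixture of deterministic impartial rules. By averaging over the noise, every prior on profiles admits a deterministic impartial rule with expected regret at most $12\log n+13$. The independence assumptions of Caragiannis et al. (2023) are therefore not needed for the existence of such a rule.

### 4.2 The cost of impartiality

A standard symmetry argument starts from the profile in which everyone nominates everyone. An agent who withdraws all her nominations moves one vote ahead, yet her chance of winning stays the same. This forces a loss of about one vote. We build a distribution on profiles under which the argument applies at many levels at once.

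**Theorem 5 (No constant regret).** *Let $K\ge2$ and $n>D$ be integers with*

$$\log(D+1)\ge(K+1)!\,\log(2K^2).$$

*For every impartial mechanism on $n$ agents, there is an approval profile $x$ with $\Delta(x)=D$ and $\operatorname{Reg}(x)\ge K-1$. Hence the worst-case regret over profiles with $\Delta(x)=D$ is at least*

$$(1-o(1))\frac{\log\log D}{\log\log\log D}\qquad\text{as }D\to\infty.$$

Taking $D=n-1$ gives the same bound in terms of $n$. In the generality of Theorem 3, a much stronger bound holds.

**Theorem 6 (Near-optimality of RPI).** *Let $K\ge2$ and $N\ge2K^{2K}$ be integers. There is a score system with $N$ players, finite report sets and scores in $[0,K]$ on which every impartial mechanism has worst-case regret at least $K-1$.*

Consider all score systems with $N$ players and scores at most $N$. By Theorems 3 and 6, the optimal worst-case regret over this class lies between

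$$\Big(\frac12-o(1)\Big)\frac{\log N}{\log\log N}\qquad\text{and}\qquad12\log N+13.$$

A substantially better bound for vote counts would therefore have to use more than the bounded influence in (2).

## 5 Discussion

The RPI framework turns noisy selection into exactly impartial selection. It shows that the price of impartiality is at most logarithmic, and Theorem 5 shows that this price is unbounded. For general score systems the order is determined up to a factor $\log\log N$.

Several questions remain. For approval ballots we have not determined the exact order, which lies between the bounds of Theorems 4 and 5. The profiles in Theorem 5 use long ballots, so constant regret may still be possible for plurality ballots. Our constants are not optimized, and Theorem 4 is informative only when $\Delta$ exceeds about 150. Finally, it would be useful to extend the backward pass to the selection of several winners.

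## Supplementary Material: Proofs

### A.1 Proofs of Lemmas 2 and 3

*Proof of Lemma 2.* By (2), blanking one report lowers each of $\tilde s_a^{(\ell)}$ and $\max_{b\ne a}\tilde s_b^{(\ell)}$ by an amount in $[0,1]$. The first amount is zero when the blanked report belongs to $a$. This proves part 1.

For part 2, put $T=2^\ell$ and apply Lemma 1 with $s_a$ lowered by $c\ge0$:

$$\mathbb P\{\mu_a^{(\ell)}(x)>c\}=\frac{e^{(s_a-c)/T}}{e^{(s_a-c)/T}+\sum_{b\ne a}e^{s_b/T}}\ge e^{-c/T}q^{(\ell)}_a(x).$$

Equality holds at $c=0$. Subtracting and using $1-e^{-c/T}\le c/T$ gives the claim. ∎

*Proof of Lemma 3.* If $a$ is a leader, then $\mu^{(\ell)}_a(x)\ge\mu_a^{(\ell)}(x^{-a})-1>0$. At most one player has a positive margin. Conversely, $\mu^{(\ell)}_a(x)>1$ implies that $a$ is the leader. Almost surely some player has a positive margin, so the probability of having no leader is at most

$$\sum_a\mathbb P\{0<\mu^{(\ell)}_a(x)\le1\}\le2^{-\ell}.\qquad∎$$

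### A.2 Proof of Theorem 1

We write peeling and post-selection as one recursion. Put $V_0(x)=\bot$. For $\ell\ge1$, put $V_\ell(x)=\bot$ if round $\ell$ has no leader at $x$. Otherwise let $j$ be the leader, let $i=V_{\ell-1}(x^{-j})$, and put

$$V_\ell(x)=\begin{cases}i,&\text{if }i\ne\bot\text{ and }\mu^{(\ell)}_j(x^{-i,j})>2,\\ j,&\text{otherwise.}\end{cases}\tag{4}$$

Unrolling (4) shows that Algorithm 2 returns $V_m(x)$.

Fix the noise. We prove by induction that $V_\ell$ is impartial, which is trivial for $\ell=0$. Suppose that $V_\ell(x)=w\ne\bot$ and that $x'$ differs from $x$ only in the report of $w$. Let $j$ be the leader of round $\ell$ at $x$.

*Case $w=j$.* Here $(x')^{-j}=x^{-j}$, so $j$ is also the leader at $x'$. The rest of (4) depends only on $x^{-j}$. Hence $V_\ell(x')=w$.

*Case $w\ne j$.* Here $w=V_{\ell-1}(x^{-j})$ and $\mu_j^{(\ell)}(x^{-w,j})>2$. Since $(x')^{-w,j}=x^{-w,j}$, Lemma 2 gives

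$$\mu^{(\ell)}_j\big((x')^{-j}\big)\ge\mu_j^{(\ell)}(x^{-w,j})-1>1.$$

Thus $j$ is the leader at $x'$. The profiles $(x')^{-j}$ and $x^{-j}$ differ only in the report of $w$, so $V_{\ell-1}((x')^{-j})=w$ by induction. The test in (4) is unchanged. Hence $V_\ell(x')=w$.

Now consider the RPI mechanism. If it selects player 1, a change in her report leaves $x^{-1}$ unchanged. If it selects $w\ne1$, then $V_m(x^{-1})=w$, and the impartiality of $V_m$ applies. ∎

### A.3 Proof of Theorem 3

Let $\gamma_a(x)=M(x)-s_a(x)$. By (2), for all $a$ and $j$,

$$\gamma_a(x)\le\gamma_a(x^{-j})+1.\tag{5}$$

Define the loss $\Gamma_\ell(x)=\gamma_{V_\ell(x)}(x)$, with $\Gamma_\ell(x)=0$ when $V_\ell(x)=\bot$. Write $R_\ell(x)=\mathbb E\,\Gamma_\ell(x)$ and $\beta_\ell=2^{-\ell}$. By Lemma 3,

$$\mathbb P\{V_\ell(x)=\bot\}\le\beta_\ell\qquad\text{for all }x\text{ and all }\ell\ge0,\tag{6}$$

where the case $\ell=0$ is trivial.

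*Step 1: one round.* Fix $x$ and $\ell\ge1$. Let $E_j$ be the event that $j$ is the leader of round $\ell$ at $x$, and let $B_j=\{0<\mu^{(\ell)}_j(x)\le3\}$. For every player $i$, Lemma 2 gives

$$\mu^{(\ell)}_j(x^{-i,j})\ge\mu^{(\ell)}_j(x^{-j})-1\ge\mu^{(\ell)}_j(x)-1.$$

So on $E_j$, the second case of (4) occurs only if $V_{\ell-1}(x^{-j})=\bot$ or $B_j$ holds. In the first case, (5) bounds the loss by $1+\Gamma_{\ell-1}(x^{-j})$. Therefore, on $E_j$,

$$\Gamma_\ell(x)\le1+\Gamma_{\ell-1}(x^{-j})+\gamma_j(x)\big(\mathbf 1\{V_{\ell-1}(x^{-j})=\bot\}+\mathbf 1_{B_j}\big).$$

The events $E_j$ are disjoint, and $\Gamma_\ell(x)=0$ outside their union. For each fixed $j$, the event $E_j$ is independent of $V_{\ell-1}(x^{-j})$, because the two use different rounds of noise. Lemmas 2 and 3 give $\mathbb P(E_j)\le q_j^{(\ell)}(x)$ and $\mathbb P(B_j)\le3\beta_\ell q_j^{(\ell)}(x)$. Taking expectations, and using (6) with $\beta_{\ell-1}=2\beta_\ell$, we obtain

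$$R_\ell(x)\le1+\max_jR_{\ell-1}(x^{-j})+5\beta_\ell\sum_jq^{(\ell)}_j(x)\,\gamma_j(x).\tag{7}$$

*Step 2: a potential.* For $\beta\ge0$, let

$$\varphi_x(\beta)=\log\sum_ae^{-\beta\gamma_a(x)}.$$

This function is convex and takes values in $[0,\log N]$. Its derivative satisfies $\varphi_x'(\beta_\ell)=-\sum_jq_j^{(\ell)}(x)\gamma_j(x)$. The tangent inequality at $\beta_\ell$, evaluated at $\beta_{\ell+1}=\beta_\ell/2$, gives

$$\beta_\ell\sum_jq_j^{(\ell)}(x)\gamma_j(x)\le2\{\varphi_x(\beta_{\ell+1})-\varphi_x(\beta_\ell)\}.\tag{8}$$

Also, (5) gives

$$\varphi_{x^{-j}}(\beta)\le\varphi_x(\beta)+\beta.\tag{9}$$

*Step 3: telescoping.* We claim that, for every profile $x$,

$$R_\ell(x)\le10\,\varphi_x(\beta_{\ell+1})+\ell+10(1-\beta_\ell).$$

This holds for $\ell=0$ because $R_0=0$. If it holds for $\ell-1$, then (7), (8) and (9) give

$$\begin{aligned}R_\ell(x)\le{}&1+10\{\varphi_x(\beta_\ell)+\beta_\ell\}+(\ell-1)+10(1-2\beta_\ell)\\&+10\{\varphi_x(\beta_{\ell+1})-\varphi_x(\beta_\ell)\},\end{aligned}$$

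which is the claim for $\ell$. With the convention $s_\bot=0$, the claim and (6) yield

$$M(x)-\mathbb E\,s_{V_m(x)}(x)\le10\log N+m+10+2^{-m}M(x).\tag{10}$$

Apply (10) at $z=x^{-1}$. We have $M(z)\le M(x)\le M(z)+1$ and $s_a(x)\ge s_a(z)$, and the default player's score is nonnegative. This proves the first bound.

For ballots, $M(x)\le n\le2^m$ and $m\le\log_2n+1$. The bound is then at most $10\log n+\log_2n+13\le12\log n+13$. ∎

### A.4 Proofs of Lemma 4 and Theorems 2 and 4

*Proof of Lemma 4.* Blanking a group removes at most one term from each $\bar d_j$, and that term lies in $[0,1]$. It removes no term when $j$ belongs to the group. This gives (2) and the statement about champions. The inequality $\bar d_j\le d_j$ is immediate.

For numbers $u_i\in[0,1]$, the Bonferroni inequalities give

$$\min\Big\{1,\sum_iu_i\Big\}\ge1-\prod_i(1-u_i)\ge\sum_iu_i-\sum_{i<i'}u_iu_{i'}.$$

Hence, with all indices different from $j$,

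$$d_j-\bar d_j\le\sum_ix_{ij}\mathbf 1\{h(i)=h(j)\}+\sum_{i<i'}x_{ij}x_{i'j}\mathbf 1\{h(i)=h(i')\}.$$

The right side has expectation at most $(d_j+d_j^2/2)/D^2\le1/D+1/2\le1$. Take $j$ to be an agent with $d_j=\Delta(x)$. ∎

*Proof of Theorem 2.* Fix the randomness. If agent 1 is selected, a change in her ballot leaves $z$ unchanged.

Suppose that $w\ne1$ is selected and changes her ballot, turning $z$ into $z'$. The number $t=\Delta(z^{-w})$ is unchanged, and both $\Delta(z)$ and $\Delta(z')$ lie in $[t,t+1]$. The function $k(\cdot)$ is nondecreasing and $k(t)=k(t+1)$, so the same $k$ is used. Only the report of the winning group has changed. By Theorem 1 that group still wins, and by Lemma 4 its champion is still $w$. The test in step 4 is unchanged, so $w$ is selected again. ∎

*Proof of Theorem 4.* Write $\Delta=\Delta(x)$ and $\Delta'=\Delta(z)$, so that $\Delta-1\le\Delta'\le\Delta$. Condition on $U$. This fixes $k$ and $D=D_k$. By the minimality of $k$,

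$$\max\{\Delta',2\}\le D\le2(\Delta+2).$$

The number of groups is at most $D^2+1\le5(\Delta+2)^2$. Also $m=k+1\le\log_2(\Delta+2)+2$ and $2^m\ge\Delta'$.

Let $Y=\bar d_w(z)$ if step 3 produces a champion $w$, and let $Y=0$ otherwise. Apply (10) conditionally on the labels, and then apply Lemma 4. This gives

$$\Delta'-\mathbb E\,Y\le1+10\log\{5(\Delta+2)^2\}+\log_2(\Delta+2)+2+10+1.\tag{11}$$

The test in step 4 can fail only on the event $F$ that some grid point lies in $[\Delta'-1,\Delta'+1]$. If $\Delta'>3$, then

$$\Delta'\,\mathbb P(F)\le\Delta'\log_2\frac{\Delta'+1}{\Delta'-1}\le\frac{2\Delta'}{(\Delta'-1)\log2}<5.$$

If $\Delta'\le3$, then $\Delta'\,\mathbb P(F)<5$ holds trivially. The selected agent receives at least $Y-\Delta'\mathbf 1_F$ votes in $x$. Combining this with (11),

$$\operatorname{Reg}(x)\le\Big(20+\frac1{\log2}\Big)\log(\Delta+2)+10\log5+20\le22\log(\Delta+2)+37.\qquad∎$$

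### A.5 Proof of Theorem 5

The proof is a double count based on a switching, a technique familiar from random graphs (Wormald, 1999).

*Step 1: layered profiles.* Put $n_0=1$, $S_g=n_0+\dots+n_g$, and

$$n_{g+1}=K^2S_g^{\,g+2}\qquad(0\le g<K).$$

Then $S_{g+1}\le2K^2S_g^{\,g+2}$, and therefore

$$\frac{\log S_{g+1}}{(g+2)!}\le\frac{\log S_g}{(g+1)!}+\frac{\log(2K^2)}{(g+2)!}.$$

Summing over $g$ gives $\log S_K\le(K+1)!\log(2K^2)\le\log(D+1)$. Enlarge $n_K$ so that $S_K=D+1$. We use only agents $1,\dots,D+1$. All other agents cast blank ballots and receive no votes.

Call a profile *layered* if these $D+1$ agents can be partitioned into levels $L_0,\dots,L_K$, with $|L_g|=n_g$, so that the following holds. Each $w\in L_g$ is nominated by all the other $D$ agents, except for a set $I(w)$ of exactly $g$ agents, and

$$I(w)\subseteq L_{<g}:=L_0\cup\dots\cup L_{g-1}.$$

Such sets exist because every level is nonempty. An agent in $L_g$ receives $D-g$ votes. The profile thus determines the levels and the sets $I(w)$, and $\Delta=D$.

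Let $\Omega$ be the set of layered profiles, with the uniform distribution. Given the levels, the sets $I(w)$ are independent and uniform among their admissible values.

*Step 2: a switching.* Fix $g<K$. For $x\in\Omega$ and $v\in L_g$, define

$$A=\{u\in L_{g+1}:v\in I(u)\},\qquad B=A\cup\{v\},$$

$$F(x,v)=\{u\in A:I(u)\setminus\{v\}\subseteq L_{<g}\}.$$

Let $y$ be obtained from $x$ by letting $v$ nominate all members of $A$ as well. Call $(y,B)$ the *key* of the pair $(x,v)$.

In $y$, each $w\in B$ misses exactly $g$ nominations, namely those of $I(w)\setminus\{v\}$. This set lies in $L_{<g+1}\setminus\{v\}$, which is disjoint from $B$. So the members of $B$ all nominate one another in $y$.

For $u\in F(x,v)$, let $x^u$ be obtained from $y$ by letting $u$ withdraw her nominations of $B\setminus\{u\}$. We claim that $x^u$ is layered, with the levels of $u$ and $v$ exchanged. There are five kinds of agent to check.

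- Agents of level at most $g$, other than $v$, keep their sets. These sets lie in $L_{<g}$, where no level has changed.
- Agent $u$ misses the $g$ nominations of $I(u)\setminus\{v\}\subseteq L_{<g}$.
- Each $w\in B\setminus\{u\}$ misses the $g+1$ nominations of $(I(w)\setminus\{v\})\cup\{u\}$. All these agents have new level at most $g$.
- Agents in $L_{g+1}\setminus A$ keep their sets, which contain neither $u$ nor $v$.
- Agents of level $h\ge g+2$ keep their sets, and the exchange does not alter $L_{<h}$.

This proves the claim. In $x^u$, the agents of level $g+1$ who miss the nomination of $u$ are exactly those in $B\setminus\{u\}$. Hence $(x^u,u)$ also has key $(y,B)$. So at least $1+|F(x,v)|$ pairs share the key of $(x,v)$.

*Step 3: counting.* A pair is determined by its key and its agent, so pairs with the same key have distinct agents. For each such pair $(x,v)$, the profiles $x$ and $y$ differ only in the ballot of $v$. Impartiality gives $p_v(x)=p_v(y)$. The values $p_v(x)$ over one key therefore sum to at most one. Summing over keys,

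$$\sum_{x\in\Omega}\sum_{v\in L_g}p_v(x)\le\#\{\text{keys}\}\le\sum_{x\in\Omega}\sum_{v\in L_g}\frac1{1+|F(x,v)|}.$$

Fix the levels and $v\in L_g$. Each $u\in L_{g+1}$ belongs to $F(x,v)$ independently, with a common probability

$$\rho\ge\binom{S_g}{g+1}^{-1}\ge S_g^{-(g+1)}.$$

A binomial variable $X$ with parameters $(r,\rho)$ satisfies $\mathbb E(1+X)^{-1}\le1/\{(r+1)\rho\}$. Hence

$$\mathbb E\sum_{v\in L_g}p_v(x)\le\frac{n_gS_g^{\,g+1}}{n_{g+1}}\le\frac1{K^2}.$$

On average over $\Omega$, the mechanism therefore selects from $L_{<K}$ with probability at most $1/K$. Every other outcome loses at least $K$ votes, including the selection of nobody, because $D\ge K$. The average regret is at least $K(1-1/K)=K-1$, so some profile attains this value.

Finally, $\log\{(K+1)!\log(2K^2)\}=(1+o(1))K\log K$, which gives the asymptotic statement. ∎

### A.6 Proof of Theorem 6

We again hide each player among the players of the next level. Reports record moves modulo two, as in the standard mod-2 homology cover of a graph. The scores are then defined by a Lipschitz extension in the manner of McShane (1934).

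*Step 1: the profiles.* Put $n_g=K^{2g}$ for $0\le g\le K$. These numbers sum to at most $2K^{2K}$, and we enlarge $n_K$ so that they sum to $N$.

An *arrangement* is a map $\lambda$ from the players to $\{0,\dots,K\}$ with $n_g$ players at level $g$. For $g<K$, a *$g$-vacancy* is a map obtained from an arrangement by moving one player from level $g$ to level $g+1$.

Form a bipartite graph $H$ by joining each arrangement to the vacancies obtained from it. Label each edge by the player who moves. A $g$-vacancy has exactly $n_{g+1}+1$ incident edges, with distinct labels. A path of length two between distinct arrangements exchanges two players on adjacent levels, and these players are the labels of its edges.

A report of player $a$ is either a set of edges labelled $a$ or an additional blank symbol. A profile without blanks is thus an edge set $c$, and we write $c_a$ for the report of $a$. Let $\partial c$ be the set of vertices of odd degree in $c$.

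Fix an arrangement $o$. Say that $c$ is *anchored* at a vertex $z$ if $\partial c=\{o\}\triangle\{z\}$. The anchor is unique when it exists. Let $\mathcal C$ be the family of edge sets anchored at an arrangement, and let $\lambda_c$ be the anchor of $c\in\mathcal C$. This family contains the empty set.

*Step 2: the scores.* We claim that, for $c,c'\in\mathcal C$ and every player $a$,

$$|\lambda_c(a)-\lambda_{c'}(a)|\le\#\{b\ne a:c_b\ne c'_b\}.\tag{12}$$

Let $J=\{b:c_b\ne c'_b\}$, and suppose that $\lambda_c(a)\ne\lambda_{c'}(a)$. The edge set $c\triangle c'$ uses only labels in $J$. Its vertices of odd degree are exactly $\lambda_c$ and $\lambda_{c'}$, so it contains a path between them.

Along this path, players of $J$ on adjacent levels are exchanged. Hence $a\in J$, and the multiset of levels occupied by $J$ is the same at every arrangement on the path. Player $a$ visits every level between $\lambda_c(a)$ and $\lambda_{c'}(a)$, so all these levels belong to that multiset. It follows that $|J|\ge|\lambda_c(a)-\lambda_{c'}(a)|+1$, which is (12).

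For an arbitrary profile $x$, define

$$s_a(x)=\max_{c\in\mathcal C}\Big(K-\lambda_c(a)-\#\{b\ne a:x_b\ne c_b\}\Big)_+.$$

This score lies in $[0,K]$ and does not depend on $x_a$. Blanking a report raises each count by zero or one, so (2) holds. By (12), for $c\in\mathcal C$,

$$s_a(c)=K-\lambda_c(a),\qquad M(c)=K.$$

*Step 3: counting.* Fix $g<K$. There are $n_g|\mathcal C|$ pairs $(c,v)$ with $c\in\mathcal C$ and $\lambda_c(v)=g$. For such a pair, let $e$ be the unique edge at $\lambda_c$ labelled $v$, and put $y=c\triangle\{e\}$. Then $y$ is anchored at a $g$-vacancy. It differs from $c$ only in the report of $v$, so $p_v(c)=p_v(y)$.

Each such $y$ arises from exactly $n_{g+1}+1$ pairs, one for each edge at its anchor, and these pairs have distinct players. Their probabilities therefore sum to at most one. Hence

$$\frac1{|\mathcal C|}\sum_{c\in\mathcal C}\ \sum_{v:\,\lambda_c(v)=g}p_v(c)\le\frac{n_g}{n_{g+1}+1}\le\frac1{K^2}.$$

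For uniform $c\in\mathcal C$, a player of level below $K$ is thus selected with probability at most $1/K$. Every other outcome loses $K$. The average regret is at least $K-1$. ∎
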